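\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\CDF}{CDF}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\PSC}{PSC}
\DeclareMathOperator{\Var}{Var}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\conj}[1]{\overline{#1}}
\newcommand{\floor}[1]{\lfloor{#1}\rfloor}
\newcommand{\ft}[1]{\widehat{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\title[Explicit Sequences with Unbounded Merit Factor]{Explicit Character Sequences with Unbounded Merit Factor}
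\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Explicit families of binary sequences with arbitrarily large asymptotic merit factor are constructed.
Each sequence is a periodically extended Legendre sequence multiplied by a pattern of signs, and the pattern is written down using power residue classes, quadratic phases, and the Chinese remainder theorem.
The record for explicit families had been $6.342061\ldots$, and the recent proof that merit factors are unbounded is existential.
The construction gives, deterministically and in polynomial time, a sequence of every large length $\ell$ with merit factor at least a constant times $(\log \ell)^{1/13}$.
It also controls crosscorrelation: any combination of mean square autocorrelation and crosscorrelation attained by a finite set of complex sequences is approached by explicit binary sequences derived from a single quadratic character.
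\end{abstract}
\maketitle

\section{Introduction}

Radar and communications systems need sequences that look unlike their own translates and unlike the translates of one another, and they need a rule for generating these sequences.
This paper gives such a rule for {\it binary sequences}, whose terms lie in $\{-1,1\}$.

Let $f=(f_0,\ldots,f_{\ell-1})$ and $g=(g_0,\ldots,g_{\ell-1})$ be nonzero complex sequences, extended by zeroes in both directions.
Their {\it aperiodic crosscorrelation at shift $s$} is $C_{f,g}(s)=\sum_j f_j\conj{g_{j+s}}$.
The {\it crosscorrelation demerit factor} and the {\it autocorrelation demerit factor} are
\[
\CDF(f,g)=\frac{\sum_{s\in\Z}|C_{f,g}(s)|^2}{C_{f,f}(0)\,C_{g,g}(0)}
\qquad\text{and}\qquad
\DF(f)=\CDF(f,f)-1,
\]
and Golay's {\it merit factor} \cite{Golay} is $\MF(f)=1/\DF(f)$.
For long random binary sequences, both demerit factors average about $1$.

The best explicit families have come from the quadratic character $\eta$ of the field $\F_p$.
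H\o holdt and Jensen \cite{Hoholdt-Jensen} obtained asymptotic merit factor $6$ from cyclic shifts of Legendre sequences.
Jedwab, Katz, and Schmidt \cite{JKS-Littlewood} raised this to $6.342061\ldots$ by periodic extension, and to our knowledge no explicit family has since been proved to do better.
Boothby and Katz \cite[Theorem 6.1]{Boothby-Katz} showed that the same number is a ceiling for a broad class of sequences formed from linear combinations of multiplicative characters.

In September 2026, OpenAI \cite{OpenAI-maxima} proved that the merit factors of binary sequences are unbounded, and soon afterwards that ultraflat polynomials with coefficients $\pm1$ exist \cite{OpenAI-ultraflat}.
The proof in \cite{OpenAI-maxima} uses a matching in a random hypergraph and a discrepancy theorem.
That paper notes that its choices are existential, and it asserts neither a rate of growth nor an efficient algorithm.
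This leaves the problem of exhibiting the sequences.

We show that the quadratic character suffices, once its coefficient is allowed to vary along the sequence.
Let $\Lambda$ and $Q$ be positive integers, and let $w\colon[0,\Lambda)\times\Z/Q\Z\to\{-1,1\}$ be a step function of its first variable.
For each prime $p>Q$, let $f^w_p$ be the binary sequence of length $\Lambda p$ whose $j$th term is
\begin{equation}\label{Abigail}
\eta(j)\, w\!\left(j/p,\; j p^{-1} \bmod Q\right),
\end{equation}
with $\eta(j)$ replaced by $1$ when $p\mid j$.
This is an interleaving of $Q$ shifted and extended Legendre sequences, each subjected to a number of sign changes that stays bounded as $p$ grows.

\begin{theorem}\label{Beatrice}
For each sufficiently large integer $m$, let $\Lambda$, $Q$, and $w$ be given by the construction of Section \ref{Felix} with $r=1$.
Then $\DF(f^w_p)$ converges as $p\to\infty$, and
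\[
\DF(f^w_p)=O(2^{-m}) \qquad\text{for every prime } p\geq\Lambda^{200}.
\]
\end{theorem}

All implied constants in this paper are absolute.
The construction makes no random choices and never searches among sequences.
Once $w$ has been tabulated, each term of $f^w_p$ costs one Legendre symbol and one table lookup.
Letting $m$ grow with the length gives the following.

\begin{theorem}\label{Conrad}
There is a constant $c>0$ and a deterministic algorithm that, given any sufficiently large $\ell$, produces in time polynomial in $\ell$ a binary sequence $f$ of length $\ell$ with $\MF(f)\geq c(\log\ell)^{1/13}$.
\end{theorem}

We now turn to crosscorrelation.
Pursley and Sarwate \cite{Pursley-Sarwate} showed that $\PSC(f,g)=\sqrt{\DF(f)\DF(g)}+\CDF(f,g)$ is at least $1$.
The quartic residue pairs of \cite{Boothby-Katz} trade autocorrelation against crosscorrelation with $\PSC$ tending to $7/6$, or slightly less after periodic extension.
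The value $1$ is attained by Golay pairs \cite{Katz-Moore} and approached by some pairs of nonbinary Chu sequences \cite{Gunther-Schmidt}.
Our construction has a parameter $\omega=(\omega_1,\ldots,\omega_r)$, which may be any {\it probability vector}, that is, any list of nonnegative reals with sum $1$.

\begin{theorem}\label{Delia}
Let $r$ be a positive integer and let $m$ be sufficiently large.
For each probability vector $\omega\in\R^r$, let $w_\omega$ be given by the construction of Section \ref{Felix}, in which $\Lambda$ and $Q$ do not depend on $\omega$.
Then for all $\omega,\omega'$ and every prime $p\geq\Lambda^{200}$,
\[
\CDF\big(f_p^{w_\omega},f_p^{w_{\omega'}}\big)=r\sum_{\nu=1}^r\omega_\nu\omega'_\nu+O(r2^{-m/2}).
\]
\end{theorem}

For instance, when $0\leq x\leq 1$, the vectors $(\frac{1+x}{2},\frac{1-x}{2})$ and $(\frac{1-x}{2},\frac{1+x}{2})$ give pairs with $\DF\to x^2$ and $\CDF\to1-x^2$ as $m\to\infty$, so that $\PSC\to1$.
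Corollary \ref{Quentin} shows that sequences of the form \eqref{Abigail} approach the demerit factors of any finite set of complex sequences.

The overall plan is due to \cite{OpenAI-maxima}.
One takes a bounded trigonometric polynomial whose frequency vectors are pairwise nonparallel up to sign, and samples it along quadratic phases on many blocks, so that different terms and blocks occupy disjoint parts of the spectrum.
The use of a direction orthogonal to just one frequency vector also comes from there.
Our main new device is to give each important frequency vector a prime of its own.
Modulo that prime, its term is a pure tone that we may place where we please, while every nonparallel term is a perfect quadratic phase sequence in the sense of Chu \cite{Chu}, whose flat spectrum is unaffected by the placement.
The size of the prime sets the height of the term's spectrum, and the Chinese remainder theorem lets us place the terms independently.
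Different terms are kept apart by power residue classes, in the manner of Wilson's difference families \cite{Wilson}.

The lengths that we require are far beyond practical use.
We do not prove uniform flatness, and we make no claim that the rate in Theorem \ref{Conrad} is close to the true growth of the largest merit factor.

Section \ref{Gavin} collects the facts about characters that we use.
Section \ref{Harriet} introduces modulated Legendre sequences, and Section \ref{Ivan} computes their asymptotic demerit factors.
Section \ref{Jocelyn} converts real modulations into binary ones.
Section \ref{Felix} gives the construction and Section \ref{Leopold} determines its spectrum.
Section \ref{Miriam} proves the three theorems above, and Section \ref{Nestor} shows that the resulting performance is optimal.

\section{Characters and Gauss Sums}\label{Gavin}

We write $e(t)=\exp(2\pi\sqrt{-1}\,t)$.
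All multiplicative characters, including the trivial one, vanish at $0$.
Let $p$ be an odd prime.
The following facts can be found in \cite[Chapter 5]{Lidl-Niederreiter}.
There is a number $\gamma_p$ of magnitude $\sqrt p$ such that
\begin{equation}\label{Olga}
\sum_{x\in\F_p}\eta(x)e(ax/p)=\eta(a)\gamma_p \qquad\text{for all } a\in\F_p.
\end{equation}
If $p\nmid a$, then
\begin{equation}\label{Pascal}
\Big|\sum_{x\in\F_p}e\big((ax^2+bx)/p\big)\Big|=\sqrt p.
\end{equation}
If $x_1,\ldots,x_d\in\F_p$ are distinct and the multiplicative characters $\chi_1,\ldots,\chi_d$ are not all trivial, then Weil's bound gives
\begin{equation}\label{Rosalind}
\Big|\sum_{x\in\F_p}\chi_1(x-x_1)\cdots\chi_d(x-x_d)\Big|\leq d\sqrt p.
\end{equation}

\begin{lemma}\label{Silas}
Let $n\mid p-1$.
For $1\leq i\leq d$, let $\cA_i$ be a union of cosets of the group of $n$th powers in $\F_p^*$, with $|\cA_i|=\delta_i(p-1)$.
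Let $z_1,\ldots,z_d$ be polynomials of degree $1$ over $\F_p$ with distinct roots.
Then the number of $x\in\F_p$ such that $z_i(x)\in\cA_i$ for all $i$ differs from $\delta_1\cdots\delta_d\,p$ by at most $dn^d\sqrt p$.
\end{lemma}
\begin{proof}
The indicator function of $\cA_i$ is a combination of the $n$ characters of order dividing $n$.
Its coefficients have magnitude at most $1$, and that of the trivial character is $\delta_i$.
Expand the product of the indicators and sum over $x$.
The term in which all characters are trivial gives $\delta_1\cdots\delta_d(p-d)$, and \eqref{Rosalind} bounds each of the other $n^d-1$ terms.
\end{proof}

We also use two results on primes.
The least prime in a reduced residue class modulo $n$ is $n^{O(1)}$ \cite{Linnik}, and the least prime exceeding $x$ is $x+O(x^{0.525})$ \cite{Baker-Harman-Pintz}.

\section{Modulated Legendre Sequences}\label{Harriet}

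Let $\Lambda$ and $Q$ be positive integers.
A {\it profile with length $\Lambda$ and period $Q$} is a function $w\colon\R\times\Z/Q\Z\to\C$ such that each $w(\cdot,u)$ has bounded variation and vanishes outside $[0,\Lambda)$.
It is {\it binary} if its values on $[0,\Lambda)$ are $\pm1$.
We put
\[
B(w)=Q\Lambda+\sum_{u}\Var w(\cdot,u),
\]
where $\Var$ denotes total variation on $\R$.
For any profile $w$ and odd prime $p>Q$, formula \eqref{Abigail} defines the {\it modulated Legendre sequence} $f^w_p$.

For $0\leq\theta<1$ and $n\in\Z$, the {\it coefficients} of $w$ are
\[
w_n(\theta)=\frac1Q\sum_{u}\int_\R w(t,u)\,e\big(-(\theta-n/Q)t-nu/Q\big)\,dt.
\]
Let $X_n$, for $n\in\Z$, be independent uniform signs, and define the {\it spectrum} of $w$ to be
\[
\Psi_w=\sum_{n\in\Z}w_n(\theta)X_n.
\]
The norms $\|\cdot\|_2$ and $\|\cdot\|_4$ average over both $\theta$ and the signs.
These signs serve only to describe the limit as $p\to\infty$, and play no part in the construction.
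Comparing the ways in which four indices can pair off, one finds for square-summable $(v_n)$ and $(w_n)$ that
\begin{multline}\label{Tabitha}
\E\Big|\sum v_nX_n\Big|^2\Big|\sum w_nX_n\Big|^2
=\sum|v_n|^2\sum|w_n|^2\\
+\Big|\sum v_n\conj{w_n}\Big|^2+\Big|\sum v_nw_n\Big|^2-2\sum|v_nw_n|^2.
\end{multline}
In particular, we have Khintchine's inequality
\begin{equation}\label{Ulric}
\E\Big|\sum w_nX_n\Big|^4\leq3\Big(\sum|w_n|^2\Big)^2.
\end{equation}

The function
\[
Z_w(\theta,x)=\sum_{k\in\Z}w(Qx+k,k)\,e\big(-\theta(Qx+k)\big)
\]
has period $1$ in $x$.
The substitution $t=Qx+k$ shows that
\begin{equation}\label{Vera}
w_n(\theta)=\int_0^1Z_w(\theta,x)e(nx)\,dx.
\end{equation}
Parseval's identity and the same substitution give
\[
\sum_n|w_n(\theta)|^2=\int_0^1|Z_w(\theta,x)|^2\,dx=\sum_{k\in\Z}\Gamma_w(k)e(-k\theta),
\]
where
\[
\Gamma_w(k)=\frac1Q\sum_u\int_\R w(t+k,u+k)\conj{w(t,u)}\,dt.
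\]
Now $|\Gamma_w(k)|\leq\Gamma_w(0)$, and $\Gamma_w(k)=0$ for $|k|\geq\Lambda$.
Hence
\begin{equation}\label{Wendell}
\|\Psi_w\|_2^2=\Gamma_w(0)
\qquad\text{and}\qquad
\|\Psi_w\|_4^4\leq3\sum_k|\Gamma_w(k)|^2\leq6\Lambda\,\Gamma_w(0)^2.
\end{equation}

\section{Asymptotic Calculations}\label{Ivan}

The next theorem reduces correlation questions about our sequences to questions about spectra.
It uses Weil's bound in the same way as \cite{JKS-Littlewood,JKS-Advances,Boothby-Katz}.
Legendre sequences multiplied by fixed periodic sign patterns are treated in \cite{JKS-Advances}, and the description of the Fourier transform of a Legendre sequence by independent signs goes back to \cite{CGPS}.

\begin{theorem}\label{Xavier}
Let $v$ and $w$ be profiles with length $\Lambda$ and period $Q$, with $|v|,|w|\leq1$ and $B(v),B(w)\leq B$.
Let $p>Q$ be an odd prime, and let $f=f^v_p$ and $g=f^w_p$.
Then
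\[
\frac1{p^2}\sum_{s\in\Z}|C_{f,g}(s)|^2=\|\Psi_v\Psi_w\|_2^2+O(B^4p^{-1/4}).
\]
\end{theorem}
\begin{proof}
Until the last paragraph we use $\eta(0)=0$ in \eqref{Abigail}.
Write $\ft g(x)=\sum_jg_je(-jx)$.
By Parseval's identity,
\begin{equation}\label{Yvonne}
\sum_s|C_{f,g}(s)|^2=\int_0^1\frac1p\sum_{\xi=0}^{p-1}\Big|\ft f\Big(\frac{\xi+\theta}p\Big)\,\ft g\Big(\frac{\xi+\theta}p\Big)\Big|^2d\theta.
\end{equation}
Fix $\theta$.
For $|n|<p/2$, let
\[
w_n'=\frac1p\sum_{x=0}^{p-1}Z_w(\theta,x/p)e(nx/p),
\]
and let $w_n'=0$ for all other $n$.
Define $v_n'$ likewise.
Every integer is uniquely of the form $j=Qx+pk$ with $0\leq x<p$, and then $jp^{-1}\equiv k\pmod Q$.
Using Fourier inversion modulo $p$ and then \eqref{Olga}, we obtain
\begin{align*}
\ft g\Big(\frac{\xi+\theta}p\Big)
&=\sum_{x=0}^{p-1}\eta(Qx)e(-\xi Qx/p)Z_w(\theta,x/p)\\
&=\eta(-Q)\gamma_p\sum_nw_n'\,\eta(Q\xi+n).
\end{align*}

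The function $Z_w(\theta,\cdot)$ is bounded by $\Lambda$ and has variation $O(B)$ over a period.
Integration and summation by parts show that both $w_n(\theta)$ and $w_n'$ are $O(B/(1+|n|))$.
Since $w_n'$ is a Riemann sum for \eqref{Vera}, we also have $w_n'-w_n(\theta)=O(B(1+|n|)/p)$ for $|n|<p/2$.
We use the latter bound for $|n|\leq\sqrt p/2$ and the former otherwise, and find that
\begin{equation}\label{Zelda}
\sum_n|w_n'|=O(B\log p),\qquad\sum_n|w_n'-w_n(\theta)|^2=O(B^2p^{-1/2}).
\end{equation}

If $|n_1|,\ldots,|n_4|<p/2$, then the average over $\xi$ of $\prod_i\eta(Q\xi+n_i)$ is $\E(X_{n_1}X_{n_2}X_{n_3}X_{n_4})+O(p^{-1/2})$.
This is immediate when the indices pair off, and follows from \eqref{Rosalind} when they do not.
So the integrand in \eqref{Yvonne}, divided by $p^2$, equals
\[
\E\Big|\sum v_n'X_n\Big|^2\Big|\sum w_n'X_n\Big|^2+O\big(B^4p^{-1/2}(\log p)^4\big).
\]
The sequences $(v_n')$, $(w_n')$, $(v_n(\theta))$, and $(w_n(\theta))$ all have Euclidean norm $O(B)$.
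By \eqref{Ulric}, \eqref{Zelda}, and H\"older's inequality, replacing $v_n'$ and $w_n'$ with $v_n(\theta)$ and $w_n(\theta)$ costs $O(B^4p^{-1/4})$.
Integrating over $\theta$ gives the formula.

Finally, replacing $\eta(0)$ with $1$ changes $\ft f/\sqrt p$ and $\ft g/\sqrt p$ by at most $\Lambda/\sqrt p$ at each point.
These functions have $L^4$ norm $O(B)$ by the case $v=w$, so the error term absorbs the change.
\end{proof}

\begin{example}
{\em The Legendre sequence itself has $\Lambda=Q=1$ and $w=1$ on $[0,1)$.
Here $w_n(\theta)=e(-\theta/2)\sin(\pi\theta)/(\pi(\theta-n))$, and \eqref{Tabitha} gives
\[
\|\Psi_w\|_4^4=3-2\int_\R\Big(\frac{\sin\pi x}{\pi x}\Big)^4dx=\frac53.
\]
We recover the asymptotic merit factor $3/2$ found in \cite{Hoholdt-Jensen}.}
\end{example}

\section{From Real Profiles to Binary Profiles}\label{Jocelyn}

Let $F$ be a profile of length $\Lambda$ with values in $[-1,1]$, and let $T$ be a prime.
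We turn $F$ into a binary profile by a form of pulse width modulation.
Let $N(t,u)$ be the integer nearest to
\[
\tfrac T2\big(1+F(\floor{Tt}/T,u)\big),
\]
with ties broken upward.
Let $d(t)$ be the least nonnegative residue of $\floor{T^3t}+\floor t\floor{T^2t}$ modulo $T$.
The {\it binary version of $F$ with resolution $T$} is the profile given for $0\leq t<\Lambda$ by
\begin{equation}\label{Ambrose}
w(t,u)=\begin{cases}+1&\text{if $d(t)<N(t,u)$,}\\-1&\text{otherwise.}\end{cases}
\end{equation}

\begin{proposition}\label{Bridget}
If $T>\Lambda B(F)$, then
\[
\|\Psi_w-\Psi_F\|_4=O\Big(1+\sqrt{\Lambda-\|\Psi_F\|_2^2}\Big).
\]
\end{proposition}
\begin{proof}
Let $F^*=2N/T-1$ for $0\leq t<\Lambda$, and let $F^*=0$ elsewhere.
Let $t$ be uniformly distributed on an interval $[a/T,(a+1)/T)$ with $a\in\Z$.
On this interval $F^*$ and $n=\floor t$ are constant, and $(b,c)=(\floor{T^2t},\floor{T^3t})$ is uniformly distributed modulo $T$.
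For each integer $k$ we have $d(t+k)\equiv c+(n+k)b\pmod T$.
Thus $d(t)$ and $d(t+k)$ are independent and uniform when $0<|k|<T$.
It follows that $w$ has mean $F^*$ on the interval, that $\Gamma_{w-F^*}(k)=0$ for all $k\neq0$, and that $\Gamma_{w-F^*}(0)=\Lambda-\Gamma_{F^*}(0)$.
By \eqref{Wendell},
\[
\|\Psi_w-\Psi_{F^*}\|_4^4\leq3\big(\Lambda-\Gamma_{F^*}(0)\big)^2.
\]

Since $F^*(t,u)$ is within $2/T$ of $F(\floor{Tt}/T,u)$, we have
\[
\int_\R|F^*(t,u)-F(t,u)|\,dt\leq 2B(F)/T<2/\Lambda
\]
for each $u$.
So $\Gamma_{F^*-F}(0)$ and $|\Gamma_{F^*}(0)-\Gamma_F(0)|$ are at most $4/\Lambda$.
Then \eqref{Wendell} gives $\|\Psi_{F^*}-\Psi_F\|_4=O(1)$, and the triangle inequality finishes the proof.
\end{proof}

The same proof works if, on each interval, $N$ is any integer in $[0,T]$ within $1$ of the displayed value.
So $F$ need only be evaluated to within $1/T$.

\section{Profiles Derived from Power Residues}\label{Felix}

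Fix a positive integer $r$ and a sufficiently large integer $m$, and put $\eps=2^{-m}$.
This section gives the whole construction, followed by two lemmata on its ingredients.

We begin with a trigonometric polynomial.
Let $K=16^m$, $q=2K^2$, and $A=q^{m^2}$.
Let $\cK$ be the set of vectors $k=(k_0,\ldots,k_{m-1})$ of odd integers with all $|k_j|<K$ and with greatest common divisor $1$.
For $k\in\cK$, put
\begin{gather*}
a_k=\sum_jk_jq^j,\qquad b_k=\sum_jk_jq^{mj},\\
c_k=\frac1{1+\eps}\prod_j\Big(1-\frac{|k_j|}K\Big)\frac{2(-1)^{(k_j-1)/2}}{\pi k_j},
\end{gather*}
and define
\[
G(y,y')=\sum_{k\in\cK}c_k\,e(a_ky+b_ky').
\]
Call $k$ {\it major} if $\prod_j|k_j|\leq8^m$, and {\it minor} otherwise.
Number the major vectors with $a_k>0$ lexicographically from $1$ to $M$.
A subscript $i\in\{1,\ldots,M\}$ will stand for the $i$th of these vectors.

Next we choose power residue classes.
Let
\[
D=2^{12m}r+1,\qquad Y=D^{77^m},
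\]
and let $P$ be the least prime congruent to $1+2Y^{12}$ modulo $4Y^{12}$.
Then $2D\mid P-1$, and $-1$ is a nonsquare in $\F_P$.
The nonzero squares are the union of $D$ cosets of the group of $2D$th powers, which we order by means of the least primitive root.
Put
\[
n_i=\Big\lfloor\frac{Dc_i^2}{r(c_1^2+\cdots+c_M^2)}\Big\rfloor,\qquad
\delta_i=\frac{n_i}{2D},\qquad\delta=\delta_1\cdots\delta_M.
\]
Take the pairs $(\nu,i)$ with $1\leq\nu\leq r$ and $1\leq i\leq M$ in lexicographic order, and let $\cA_{\nu,i}$ be the union of the next $n_i$ cosets.
There are enough cosets, since $r\sum n_i\leq D$.
The $2rM$ sets $\pm\cA_{\nu,i}$ are pairwise disjoint.
We call $\nu$ a {\it band}.

Now we define blocks.
Let $R=2a_1\cdots a_M$.
For $0\leq s<R$, consider the affine functions
\[
z_{i,s}(\alpha,\beta)=a_i\alpha+b_i\beta+\floor{a_is/R+1/2}
\]
on $\F_P^2$.
A {\it $k$-line} is a line on which $a_k\alpha+b_k\beta$ is constant.
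It is {\it exceptional for $s$} if it contains a common zero of two of the functions $z_{1,s},\ldots,z_{M,s}$.
A {\it block of band $\nu$} is a triple of integers $(s,\alpha,\beta)$, with $0\leq s<R$ and $0\leq\alpha,\beta<P$, such that
\begin{itemize}
\item $z_{i,s}(\alpha,\beta)\in\cA_{\nu,i}$ for every $i$, and
\item for no $k\in\cK$ does $(\alpha,\beta)$ lie on a $k$-line that is exceptional for $s$.
\end{itemize}
Let $H_\nu$ be the number of blocks of band $\nu$, and let $H=\sum H_\nu$.
Number all the blocks $h=0,\ldots,H-1$, by band and then lexicographically.
To $k\in\cK$ and the block $h=(s,\alpha,\beta)$ we attach the real interval
\[
J_{k,h}=\Big\{\frac1P\Big(a_k\alpha+b_k\beta+\frac{a_k(s+x)}R\Big):0\leq x<1\Big\}.
\]

Each index $i$ now receives its own prime.
Let $p_i$ be the least prime other than $p_1,\ldots,p_{i-1}$ with
\begin{equation}\label{Cedric}
p_i\geq(1+\eps)\,a_i\delta P/\delta_i,
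\end{equation}
and let
\[
Q=p_1\cdots p_M,\qquad\Lambda=(RPQ)^{32}.
\]
Let $\rho_{i,h}$ be the number of blocks $h'<h$ in the band of $h$ for which $J_{i,h'}$ and $J_{i,h}$ coincide modulo $1$.
Define the {\it offset} $o_{i,h}$ by
\begin{equation}\label{Daphne}
a_i\,(Q/p_i)\,o_{i,h}\equiv\rho_{i,h}-\floor{\min J_{i,h}}\pmod{p_i}.
\end{equation}

Finally, let $\omega$ be a probability vector in $\R^r$.
Give each block $h$ of band $\nu$ the length $L_h=\omega_\nu\Lambda/H_\nu$, and divide $[0,\Lambda)$ into consecutive intervals $[t_h,t_h+L_h)$.
For $h=(s,\alpha,\beta)$ and $0\leq\tau<L_h$, define $F_\omega(t_h+\tau,u)=G(y,y')$, where
\begin{equation}\label{Edgar}
\begin{aligned}
y&=(2AH+h)\tau+\frac1{PQ}\Big(\alpha\tau+\frac{s\tau}R+\frac{\tau^2}{2RL_h}\Big)+\sum_{i=1}^M\frac{b_iu^2+o_{i,h}u}{p_i},\\
y'&=\frac{\beta\tau}{PQ}-\sum_{i=1}^M\frac{a_iu^2}{p_i}.
\end{aligned}
\end{equation}
Our profile $w_\omega$ is the binary version \eqref{Ambrose} of $F_\omega$, with resolution $T$ equal to the least prime exceeding $\Lambda^3$.

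\begin{lemma}\label{Fiona}
\leavevmode
\begin{enumerate}
\item[(i)] The function $G$ is real, and $|G|\leq1$.
\item[(ii)] The $a_k$ are distinct and nonzero, and $|a_k|,|b_k|<A$.
If $k,l\in\cK$ and $l\neq\pm k$, then $0<|a_kb_l-a_lb_k|<A$.
\item[(iii)] We have $M\leq77^m$ and $c_i^2\geq2^{-11m}$, and
\[
\sum_{k\text{ minor}}c_k^2\leq\eps,\qquad2\sum_{i=1}^Mc_i^2=1+O(\eps).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\sigma$ be the Fej\'er mean, with multipliers $1-|n|/K$, of the square wave $\operatorname{sgn}\cos2\pi x$.
For odd $d\geq 1$, the terms of $\sigma$ whose frequencies are divisible by $d$ form a Fej\'er mean of $\pm d^{-1}\operatorname{sgn}\cos2\pi dx$, so their sum is bounded by $1/d$.
By M\"obius inversion, the terms of $\sigma(x_0)\cdots\sigma(x_{m-1})$ with frequency vectors outside $\cK$ have a sum bounded by $\sum_{d\geq3}d^{-m}\leq\eps$.
The other terms have coefficients $(1+\eps)c_k$, and their sum is real and bounded by $1+\eps$.
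Setting $x_j=q^jy+q^{mj}y'$ proves (i).
Since $\|\sigma\|_2^2=1-O((\log K)/K)$, we also obtain
\begin{equation}\label{Gideon}
\sum_{k\in\cK}c_k^2=1-O(\eps).
\end{equation}

A nonzero integer polynomial whose coefficients have magnitude less than $q$ does not vanish at $q$.
If its degree is less than $m^2$, then its value at $q$ has magnitude less than $A$.
Apply this to $a_k$, $b_k$, $a_k-a_l$, and
\[
a_kb_l-a_lb_k=\sum_{0\leq j,j'<m}(k_jl_{j'}-l_jk_{j'})q^{j+mj'}.
\]
Two vectors of $\cK$ are parallel only if they agree up to sign, so (ii) follows.

The sum of $|n|^{-3/2}$ over all odd integers $n$ is less than $3.4$.
Hence $M\leq(8^{3/2}\cdot3.4)^m\leq77^m$, and
\[
\sum_{k\text{ minor}}c_k^2\leq8^{-m/2}\Big(\frac4{\pi^2}\cdot3.4\Big)^m\leq\eps.
\]
With \eqref{Gideon} and $c_{-k}=c_k$, this gives the estimate for $2\sum c_i^2$.
A major vector has all $|k_j|\leq K/2$, so $|c_i|\geq\frac12(8\pi)^{-m}\geq2^{-5m-1}$.
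\end{proof}

We record some consequences.
The number $Y$ is at least as large as each of $A$, $|\cK|$, $r$, $1/\eps$, $2^M$, and $D^M$.
Also $n_i\geq2^m$, so
\begin{equation}\label{Hester}
\delta_i=(1+O(\eps))\,c_i^2/r\qquad\text{and}\qquad\delta\geq(2D)^{-M}\geq Y^{-2}.
\end{equation}
As $P>Y^{12}$, the right-hand side of \eqref{Cedric} exceeds $Y^{10}$.
The prime $p_i$ is among the first $M\leq Y$ primes from that point on, so the bound on prime gaps in Section \ref{Gavin} gives
\begin{equation}\label{Isidore}
p_i=(1+O(\eps))\,a_i\delta P/\delta_i.
\end{equation}
Since $P$ and all the $p_i$ exceed $A$, the $a_k$ and the determinants in Lemma \ref{Fiona}(ii) are invertible modulo each of these primes.
In particular, \eqref{Daphne} has a solution.

\begin{lemma}\label{Josephine}
Fix a band $\nu$.
\begin{enumerate}
\item[(i)] We have $H_\nu=(1+O(\eps))\delta RP^2$.
\item[(ii)] If $k$ is minor, then each point of $\R/\Z$ lies in $J_{k,h}$ for at most $2|a_k|\delta P$ blocks $h$ of band $\nu$.
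\item[(iii)] We have $\rho_{i,h}<p_i$ for every $i$ and every block $h$ of band $\nu$.
\item[(iv)] For fixed $i$, any two of the intervals $J_{i,h}$ are equal or disjoint modulo $1$, and each lies in an interval $[n,n+1)$ with $n\in\Z$.
If $h$ has band $\nu$, then modulo $1$ we have $J_{i,h}\subseteq[(z-\frac12)/P,(z+\frac12)/P)$ for some $z\in\cA_{\nu,i}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $s$ and a $k$-line that is not exceptional for $s$.
If $k$ is minor, then the functions $z_{i,s}$ restrict to polynomials of degree $1$ on this line, and their roots are distinct.
By Lemma \ref{Silas}, the number of points on the line that satisfy the first condition for a block differs from $\delta P$ by at most
\[
M(2D)^M\sqrt P\leq Y^3\sqrt P\leq\eps\delta P.
\]
If $k$ is the $i$th major vector, then $z_{i,s}$ is constant on the line.
Applying the lemma to the other $M-1$ functions bounds the number of such points by $(1+\eps)\delta P/\delta_i$.

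For each $s$, there are at most $|\cK|M^2\leq Y^3$ exceptional lines in all, and they contain at most $Y^3P\leq\eps\delta P^2$ points.
Summing over the $P$ parallel lines of one minor vector, and then over $s$, proves (i).

Suppose that $\phi\in J_{k,h}+\Z$.
In the notation defining $J_{k,h}$, we have $a_k(s+x)/R\equiv P\phi\pmod1$.
This congruence has exactly $|a_k|$ solutions $s+x$ in $[0,R)$.
Each solution determines $s$ and the value of $a_k\alpha+b_k\beta$ modulo $P$, and so determines a $k$-line.
Exceptional lines contain no blocks, so the counts above prove (ii).
For the $i$th major vector they show, by \eqref{Cedric}, that $\phi$ lies in at most $p_i$ intervals from band $\nu$.
This proves (iii).

Since $2a_i\mid R$, the numbers $1$ and $1/(2P)$ are integer multiples of $a_i/(RP)$.
The interval $J_{i,h}$ runs between two consecutive multiples of $a_i/(RP)$.
This gives (iv), with $z=z_{i,s}(\alpha,\beta)$.
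\end{proof}

Note that $H\leq RP^2$, because no triple belongs to two bands.
Each $F_\omega(\cdot,u)$ has at most $H+1$ jumps, and between them its derivative is $O(|\cK|A^2H)$.
Each $w_\omega(\cdot,u)$ has at most $\Lambda T^3+1$ jumps, and $T\leq2\Lambda^3$.
By the choice of $\Lambda$,
\begin{equation}\label{Kendrick}
B(F_\omega)\leq\Lambda^2\qquad\text{and}\qquad B(w_\omega)\leq\Lambda^{11}.
\end{equation}

\section{Spectra of the Power Residue Profiles}\label{Leopold}

We retain the notation of Section \ref{Felix}.
The spectrum of $w_\omega$ turns out to have nearly constant magnitude on each of $r$ fixed sets.

\begin{proposition}\label{Lucinda}
There are disjoint sets $E_1,\ldots,E_r\subseteq[0,1)$, each of measure $(1+O(\eps))/r$, with the following property.
For each probability vector $\omega$, there is a nonnegative function $\Phi_\omega$ of $\theta$ that vanishes outside $\bigcup E_\nu$, satisfies $\Phi_\omega^2=(1+O(\eps))r\omega_\nu$ on $E_\nu$, and has
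\[
\big\|\Lambda^{-1/2}|\Psi_{w_\omega}|-\Phi_\omega\big\|_4=O(\sqrt\eps).
\]
\end{proposition}
\begin{proof}
Expanding $G$ in \eqref{Edgar}, we have
\[
F_\omega(t,u)=\sum_{k\in\cK}\sum_hc_k\,g_{k,h}(t)\,\psi_{k,h}(u),
\]
where blocks of length $0$ contribute nothing.
Here $g_{k,h}$ is a quadratic phase supported on the interval of block $h$.
Its instantaneous frequency sweeps the interval
\[
I_{k,h}=a_k(2AH+h)+J_{k,h}/Q,
\]
whose length is $|a_k|/(RPQ)<1/Q$.
The periodic factor is
\[
\psi_{k,h}(u)=\prod_{i=1}^Me\Big(\frac{(a_kb_i-b_ka_i)u^2+a_ko_{i,h}u}{p_i}\Big).
\]
Write $\ft\psi(n)=Q^{-1}\sum_u\psi(u)e(-nu/Q)$.
By Lemma \ref{Magnus} below, the spectrum of $g_{k,h}\psi_{k,h}$ is within $O((\Lambda RPQ)^{3/8})$ in $L^4$ of a sum $\sum_nU_{k,h,n}(\theta)X_n$ with
\begin{equation}\label{Nadia}
|U_{k,h,n}(\theta)|^2=\begin{cases}L_hRPQ\,|\ft\psi_{k,h}(n)|^2/|a_k|&\text{if $\theta-n/Q\in I_{k,h}$,}\\0&\text{otherwise.}\end{cases}
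\end{equation}
There are at most $YRP^2$ pairs $(k,h)$, and $\Lambda^{1/8}=(RPQ)^4$.
So
\begin{equation}\label{Oswald}
\|\Psi_{F_\omega}-\Psi'-\Psi''\|_4=O(\eps\sqrt\Lambda),
\end{equation}
where $\Psi'$ and $\Psi''$ are the sums of the terms $c_kU_{k,h,n}(\theta)X_n$ with $k$ major and with $k$ minor, respectively.

The integers $a_k(2AH+h)$ are distinct for distinct pairs $(k,h)$, because the $a_k$ are distinct and nonzero and $|a_kh|<AH$.
Also $J_{k,h}\subseteq(-3A,3A)$ and $Q>6A$.
Thus the intervals $I_{k,h}$ are pairwise disjoint.
For given $\theta$ and $n$, at most one of the numbers $U_{k,h,n}(\theta)$ is therefore nonzero.
In particular, $\Psi'$ and $\Psi''$ are orthogonal.

Suppose first that $k$ is minor.
Every factor of $\psi_{k,h}$ then has a nonzero quadratic coefficient, so $|\ft\psi_{k,h}(n)|^2=1/Q$ for all $n$, by \eqref{Pascal} and the Chinese remainder theorem.
Hence $\sum_n|U_{k,h,n}(\theta)|^2$ equals $L_hRP/|a_k|$ if $Q\theta\in J_{k,h}+\Z$, and is zero otherwise.
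By Lemma \ref{Josephine}(i),(ii),
\[
\sum_h\sum_n|U_{k,h,n}(\theta)|^2\leq\sum_\nu\frac{\omega_\nu\Lambda}{H_\nu}\cdot2\delta RP^2=O(\Lambda).
\]
The disjointness of the $I_{k,h}$, together with \eqref{Ulric} and Lemma \ref{Fiona}(iii), now gives
\begin{equation}\label{Priscilla}
\|\Psi''\|_4=O(\sqrt{\eps\Lambda}).
\end{equation}

Now let $k$ be the $i$th major vector.
The $i$th factor of $\psi_{i,h}$ is $e(a_io_{i,h}u/p_i)$, and all the other factors have nonzero quadratic coefficients.
So $|\ft\psi_{i,h}(n)|^2=p_i/Q$ if $n\equiv a_i(Q/p_i)o_{i,h}\pmod{p_i}$, and $\ft\psi_{i,h}(n)=0$ otherwise.
Let $J^\circ_{i,h}\subseteq[0,1)$ be the set of fractional parts of the points of $J_{i,h}$, and put
\[
S_{i,h}=\{\theta\in\R/\Z:Q\theta\in\rho_{i,h}+J^\circ_{i,h}+p_i\Z\}.
\]
This set has measure $a_i/(RPp_i)$.
By \eqref{Daphne} and \eqref{Nadia}, the term $(i,h)$ of $\Psi'$ vanishes outside $S_{i,h}$.
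On $S_{i,h}$ it involves just one $n$, so its squared magnitude does not depend on the signs.
By \eqref{Hester}, \eqref{Isidore}, and Lemma \ref{Josephine}(i), this squared magnitude is
\begin{equation}\label{Rupert}
\frac{c_i^2L_hRPp_i}{a_i}=(1+O(\eps))\frac{c_i^2}{\delta_i}\cdot\frac{\delta RP^2}{H_\nu}\cdot\omega_\nu\Lambda=(1+O(\eps))r\omega_\nu\Lambda,
\end{equation}
where $\nu$ is the band of $h$.
The term belonging to $-k$ has the same magnitude on $-S_{i,h}$, and vanishes elsewhere.

We claim that all the sets $\pm S_{i,h}$ are disjoint, apart from endpoints.
By Lemma \ref{Josephine}(iv), the integer nearest to $PQ\theta$ lies in $\pm\cA_{\nu,i}$ modulo $P$ when $\theta\in\pm S_{i,h}$.
So $\theta$ determines the sign, the band, and $i$.
Next, for $\theta\in S_{i,h}$, the fractional part of $Q\theta$ determines $J^\circ_{i,h}$.
By Lemma \ref{Josephine}(iii), the residue of $\floor{Q\theta}$ modulo $p_i$ determines $\rho_{i,h}$.
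Within a band, these two data determine $h$, which proves the claim.

Let $E_\nu$ be the union of the interiors of the sets $\pm S_{i,h}$, over all $i$ and all blocks $h$ of band $\nu$.
It does not depend on $\omega$, and its measure is
\[
2H_\nu\sum_i\frac{a_i}{RPp_i}=(1+O(\eps))\sum_i2\delta_i=\frac{1+O(\eps)}r.
\]
Let $\Phi_\omega=\Lambda^{-1/2}|\Psi'|$, redefined to be zero at the endpoints.
By the claim and \eqref{Rupert}, this function has the required values, and $\|\Psi'\|_2^2=(1+O(\eps))\Lambda$.

Since $\Psi'$ and $\Psi''$ are orthogonal, \eqref{Oswald} gives $\|\Psi_{F_\omega}\|_2^2\geq(1-O(\eps))\Lambda$.
Proposition \ref{Bridget} applies, by Lemma \ref{Fiona}(i) and \eqref{Kendrick}, and shows that $\|\Psi_{w_\omega}-\Psi_{F_\omega}\|_4=O(\sqrt{\eps\Lambda})$.
Combining this with \eqref{Oswald} and \eqref{Priscilla} completes the proof.
\end{proof}

It remains to supply the stationary phase estimate used above.

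\begin{lemma}\label{Magnus}
Let $I$ be an interval with distinct endpoints $\lambda_0$ and $\lambda_1$.
Let $g$ be supported on $[t_0,t_0+L)\subseteq[0,\Lambda)$, where it is given by
\[
g(t_0+\tau)=e\Big(\lambda_0\tau+\frac{(\lambda_1-\lambda_0)\tau^2}{2L}\Big).
\]
Let $\psi\colon\Z/Q\Z\to\C$ have values of magnitude $1$, and put $\kappa=\sqrt{L/|I|}$.
Then there are functions $U_n(\theta)$, of magnitude $\kappa|\ft\psi(n)|$ when $\theta-n/Q\in I$ and zero otherwise, such that
\[
\Big\|\Psi_{g\psi}-\sum_nU_nX_n\Big\|_4=O\big(\max(1,\kappa)^{3/4}\big).
\]
\end{lemma}
\begin{proof}
The $n$th coefficient of the profile $g\psi$ is $\ft g(\theta-n/Q)\ft\psi(n)$, where $\ft g(\lambda)=\int g(t)e(-\lambda t)\,dt$.
Completing the square shows that $\ft g(\lambda)$ is a number of magnitude $\kappa$ times the integral of $e(\pm x^2/2)$ from $\kappa(\lambda_0-\lambda)$ to $\kappa(\lambda_1-\lambda)$.
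The integral of $e(\pm x^2/2)$ over $\R$ has magnitude $1$, and its tail beyond $x\geq0$ is $O(1/(1+x))$.
So $\ft g=g_1+g_2$, where $g_1$ has magnitude $\kappa$ on $I$ and vanishes elsewhere, and
\[
g_2(\lambda)=O\Big(\sum_{j=0}^1\frac{\kappa}{1+\kappa|\lambda-\lambda_j|}\Big).
\]
This bound increases with $\kappa$, so it remains true with $\kappa'=\max(1,\kappa)$ in place of $\kappa$.
Let $U_n(\theta)=g_1(\theta-n/Q)\ft\psi(n)$.
For each residue $b$ modulo $Q$,
\[
\sum_{n\equiv b}|g_2(\theta-n/Q)|^2=O\Big(1+\sum_{j=0}^1\frac{\kappa'^2}{(1+\kappa'\operatorname{dist}(\theta-b/Q-\lambda_j,\Z))^2}\Big).
\]
As a function of $\theta$, this has $L^2$ norm $O(\kappa'^{3/2})$.
Since $\sum_b|\ft\psi(b)|^2=1$, the same bound holds for $\sum_n|g_2(\theta-n/Q)\ft\psi(n)|^2$.
Now apply \eqref{Ulric}.
\end{proof}

\section{Asymptotic Autocorrelation Merit Factor is Unbounded}\label{Miriam}

Let $p\geq\Lambda^{200}$ be prime.
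Theorem \ref{Xavier} and \eqref{Kendrick} give
\begin{equation}\label{Sabine}
\CDF\big(f_p^{w_\omega},f_p^{w_{\omega'}}\big)=\Lambda^{-2}\|\Psi_{w_\omega}\Psi_{w_{\omega'}}\|_2^2+O(\Lambda^{42}p^{-1/4}).
\end{equation}
The error term is $O(\eps)$, and it tends to $0$ as $p\to\infty$.

\begin{proof}[Proof of Theorem \ref{Beatrice}]
Here $r=1$.
Let $\Theta=\Lambda^{-1/2}|\Psi_w|$, and let $\Phi$ be the function in Proposition \ref{Lucinda}.
As $w$ is binary, \eqref{Wendell} shows that $\|\Theta\|_2=1$.
So by \eqref{Sabine}, $\DF(f^w_p)$ converges to
\[
\|\Theta\|_4^4-1=\|\Theta^2-1\|_2^2,
\]
and is within $O(\eps)$ of this limit when $p\geq\Lambda^{200}$.
We have $\Phi^2=1+O(\eps)$ on a set of measure $1-O(\eps)$, and $\Phi=0$ elsewhere.
Thus $\|\Phi^2-1\|_2=O(\sqrt\eps)$.
Also
\[
\|\Theta^2-\Phi^2\|_2\leq\|\Theta-\Phi\|_4\|\Theta+\Phi\|_4=O(\sqrt\eps).
\]
Hence $\|\Theta^2-1\|_2^2=O(\eps)$.
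\end{proof}

\begin{proof}[Proof of Theorem \ref{Conrad}]
Again let $r=1$.
Linnik's theorem gives $\log P=O(m\,77^m)$.
Then $\log Q=O(M\log P)$ and $\log R=O(Mm^3)$, so $\log\Lambda=O(m\,77^{2m})=o(2^{13m})$.
Take $m=\floor{(\log_2\log\ell)/13}$.
For large $\ell$ we have $\Lambda^{201}\leq\ell$ and $\eps\leq2(\log\ell)^{-1/13}$.

Let $p$ be the least prime exceeding $\ell/\Lambda$, and let $f$ consist of the first $\ell$ terms of $f^w_p$.
The number of terms removed is $\Delta=O(\Lambda p^{0.525})$.
Their Fourier transform is bounded by $\Delta$ and has $L^2$ norm $\sqrt\Delta$, so its $L^4$ norm is at most $\Delta^{3/4}$.
Since $p\geq\Lambda^{200}$, we have $\Delta=O(\eps\ell)$ and $\Delta^{3/4}=O(\eps\sqrt\ell)$.
Theorem \ref{Beatrice} and the triangle inequality give $\|\ft f\|_4\leq(1+O(\eps))\sqrt\ell$.
Therefore $\DF(f)=\ell^{-2}\|\ft f\|_4^4-1=O(\eps)$.

Every set enumerated in Section \ref{Felix} has at most $\ell$ elements, and all the primes can be found by trial division.
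The $n_i$ are integer parts of rational numbers, because the powers of $\pi$ cancel.
By the remark after Proposition \ref{Bridget}, the values of $F_\omega$ are needed only to within $1/T$.
So $f$ can be computed in time polynomial in $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Delia}]
By Proposition \ref{Lucinda}, we have $\|\Phi_\omega\|_4=O(r^{1/4})$ and
\[
\|\Phi_\omega\Phi_{\omega'}\|_2^2=(1+O(\eps))\,r\sum_\nu\omega_\nu\omega'_\nu.
\]
The same proposition and H\"older's inequality show that the main term of \eqref{Sabine} differs from this by $O(r^{3/4}\sqrt\eps)$.
\end{proof}

\section{Optimum Performance}\label{Nestor}

The {\it demerit matrix} of nonzero sequences $f_1,\ldots,f_N$ is the matrix with entries $\CDF(f_a,f_b)$.
Its diagonal entries are $1+\DF(f_a)$.
A matrix is {\it completely positive} if it is a finite sum of matrices $vv^{\mathsf T}$ in which the vectors $v$ have nonnegative entries.
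Such matrices form a closed convex cone.

\begin{corollary}\label{Quentin}
For a real symmetric $N\times N$ matrix $\cM$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\cM$ is a limit of demerit matrices of complex sequences.
\item[(ii)] The matrix $\cM^+$ formed by adjoining an initial row and column of ones to $\cM$ is completely positive.
\item[(iii)] $\cM$ is a limit of demerit matrices of the binary sequences of Theorem \ref{Delia}.
\end{enumerate}
\end{corollary}
\begin{proof}
Clearly (iii) implies (i).
If $\cM$ is the demerit matrix of $f_1,\ldots,f_N$, then $\cM^+=\int_0^1v(x)v(x)^{\mathsf T}dx$, where $v_0=1$ and $v_a=|\ft{f_a}|^2/C_{f_a,f_a}(0)$.
So (i) implies (ii).

Assume (ii), and write $\cM^+$ as a sum of matrices $vv^{\mathsf T}$.
Perturb the vectors slightly so that each $v_0^2$ is positive and rational.
Then split each summand into equal parts, so that all the resulting vectors $v^{(1)},\ldots,v^{(r)}$ have the same initial entry.
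Rescale each coordinate by a factor close to $1$ to restore the initial row of ones.
Now $v^{(\nu)}_0=1/\sqrt r$, so for each $a$ the numbers $\omega^{(a)}_\nu=v^{(\nu)}_a/\sqrt r$ form a probability vector.
Moreover $r\sum_\nu\omega^{(a)}_\nu\omega^{(b)}_\nu$ is as close to $\cM_{a,b}$ as we wish.
Letting $m\to\infty$ in Theorem \ref{Delia} gives (iii).
\end{proof}

Thus, for any fixed number of sequences, restricting to binary sequences of the form \eqref{Abigail} costs nothing in asymptotic mean square correlation.

\end{document}
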